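\documentclass{amsproc}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\BA}{\mathbb{A}}\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fd}{\mathfrak{d}}\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fk}{\mathfrak{k}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}\newcommand{\fr}{\mathfrak{r}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CD}{\mathcal{D}}\newcommand{\CJ}{\mathcal{J}}\newcommand{\CT}{\mathcal{T}}
\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\vol}{\mathrm{vol}}\newcommand{\ur}{\mathrm{ur}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\RN}{\mathrm{N}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
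\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pure Cubic Extensions and Tetrahedral Forms]{On the $2$-Torsion of Pure Cubic Extensions and the Number of Tetrahedral Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mean size of the $2$-torsion in the class groups of cyclic cubic extensions, ordered by discriminant, of any number field containing the cube roots of unity. The same is done for pure cubic fields over $\BQ$. Over the former fields, we deduce the weak Malle conjecture for $A_4$, and with it the exponent of growth of the number of tetrahedral cusp forms on $\GL_2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Automorphic Motivations}
In \cite{Qi1}, Qi evaluated the Fourier transform of the Bessel functions for $\PGL_2(\BC)$. His formula supplies the complex places in the Waldspurger formula. A regularized version of it \cite{Qi2} does the same for Venkatesh's count \cite{Ve} of dihedral cusp forms by the Kuznetsov formula.

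This second application is the first case of a larger problem, that of counting the cusp forms on $\GL_2$ of Galois type (see \cite{MV,BG}). The next case is the tetrahedral one. Up to twist, a tetrahedral form is an $A_4$-extension, and so it comes from a cyclic cubic extension together with a quadratic ray class character. The obstacle to counting such forms is the $2$-torsion in the class groups of cyclic cubic extensions.

We shall find the mean value of this $2$-torsion whenever the base field contains the cube roots of unity. Neither the trace formula nor Bessel functions enter the proof. We count instead the binary quartic forms with tetrahedral symmetry, which form a quadric in $\mathbb P^4$.

\subsection{Statement of Results}
Let $F$ be a number field of degree $d$. A cubic extension $L/F$ is \emph{pure} if $L=F(\sqrt[3]{J})$ with $J\in F^\times$. If $\sqrt{-3}\in F$, these are exactly the cyclic cubic extensions. Let $\Cl(L/F)$ be the kernel of the norm $\Cl(L)\to\Cl(F)$, and put $h(J)=|\Cl(L/F)[2]|$. A finite place $v$ of $F$ is called \emph{exceptional} for $J$, or for $L$, if $v(3)$ is odd and $J$ is a cube in $F_v$.

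\begin{thm}\label{thm: main}
Let $r\in\{0,1\}$, and if $r=1$ assume that $v(3)$ is odd for some $v$. Order the pure cubic extensions $L/F$ with exactly $r$ exceptional places by the norm of their discriminants. Then the mean value of $|\Cl(L/F)[2]|$ exists and is equal to
\[
1+2^{1-d-r}.
\]
\end{thm}

\begin{cor}\label{cor: odd}
{\rm(1)} If $\sqrt{-3}\in F$, the mean of $|\Cl(L/F)[2]|$ over all cyclic cubic extensions is $1+2^{1-d}$, and those with $|\Cl(L/F)|$ odd have lower density at least $1-2^{1-d}/3$. In particular, at least $5/6$ of the cyclic cubic extensions of $\BQ(\sqrt{-3})$ have odd class number.

{\rm(2)} Among the fields $\BQ(\sqrt[3]{m})$, with $m$ cube-free, the mean of $|\Cl[2]|$ is $2$ for $m\not\equiv\pm1 \pmod 9$ and $3/2$ for $m\equiv\pm1\pmod 9$. At least half of the latter fields have odd class number.
\end{cor}

\begin{rem}
The value in {\rm(1)} agrees with the Cohen--Martinet heuristics \cite{CM}, as corrected for roots of unity by Malle \cite{Ma2} and by Sawin and Wood \cite{SW}. The dichotomy in {\rm(2)} may be compared with the numerical observations in \cite{ShW}.
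\end{rem}

The mean of $|\Cl[2]|$ over all cubic fields was found by Bhargava \cite{Bh}, and over $n$-monogenized cubic fields by Bhargava, Hanke and Shankar \cite{BHS}. Closest to this paper is the work of Ruth \cite{Ru} and of Alp\"oge, Bhargava and Shnidman \cite{ABS}, who count orbits on a quadric by the circle method in order to average $2$-Selmer groups of curves with $j=0$. That method orders the family by the size of a single coefficient. For $\BQ(\sqrt[3]{ab^2})$ this means $ab^2$, and almost all fields then have $b$ small. The discriminant is essentially $(ab)^2$, and under this ordering all relative sizes of $a$ and $b$ matter.

Our proof has two steps. The first is an upper bound for every shape of box. Fix a finite set $S$ of places as in \S\ref{sec: notation}. Let $\fa(J)$, respectively $\fb(J)$, be the product of the primes $\fp\notin S$ with $v_\fp(J)\equiv-1$, respectively $1$, modulo $3$, and write $|\fa|$ for the norm of $\fa$.

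\begin{thm}\label{thm: box}
For $1\leqslant A\leqslant B$, the sum of $h(J)$ over the nontrivial classes $J\in F^\times/F^{\times3}$ with $|\fa(J)|\leqslant A$ and $|\fb(J)|\leqslant B$ is
\[
\ll AB\big(1+(A/B)^{1/6}(\log 2A)^{19/20}\big).
\]
\end{thm}

The idea is that, for fixed $\fa$, the relevant quartic forms lie in a lattice which is self-dual for the equation of the quadric. Such a lattice has too many short vectors only if it contains a short isotropic plane. Isotropic planes are parametrized by binary \emph{cubic} forms, and these can be counted on average over $\fa$. We use Bhargava's averaging over a fundamental domain \cite{Bh,BS}, and the role given to short subspaces is inspired by \cite{EMM}.

In the second step, Theorem \ref{thm: box} lets us discard the nearly square boxes. In the remaining ones we combine non-divergence of closed orbits with the Hardy--Littlewood asymptotic and a sieve.

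\begin{cor}\label{cor: Malle}
Let $N_F(X)$ be the number of quartic extensions $E/F$, with Galois group $A_4$ or $S_4$, whose discriminant lies in $-3F^{\times2}$ and has norm at most $X$. Then, for $X$ large,
\[
X^{1/2}\log X\ll N_F(X)\ll X^{1/2}(\log X)^4 .
\]
\end{cor}

If $\sqrt{-3}\in F$, then $N_F(X)$ counts all the $A_4$-quartic extensions, and Corollary \ref{cor: Malle} proves the weak form of Malle's conjecture \cite{Ma1} for $A_4$ over $F$. To our knowledge, the exponent $1/2$ was not known over any number field. Over $\BQ$ one has the upper bounds $X^{5/6+\varepsilon}$ of Wong \cite{Wo} and $X^{0.7785}$ of \cite{BSTTTZ}.

Three things are not achieved here. Cyclic cubic extensions of $\BQ$ are not pure, so $A_4$ over $\BQ$ is not covered. We do not obtain the power $(\log X)^2$ that Malle predicts when $\sqrt{-3}\in F$. For extensions with two or more exceptional places, we only prove that the mean of $h$ is bounded.

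\subsection{An Application in Representation Theory: Tetrahedral Forms}

\begin{thm}\label{thm: tetra}
Suppose that $\sqrt{-3}\in F$. Up to twist, the number of cuspidal representations $\pi$ of $\GL_2$ over $F$ of tetrahedral type, for which the conductor of $\mathrm{Ad}\,\pi$ has norm at most $X$, is $\gg X^{1/2}\log X$ and $\ll X^{1/2}(\log X)^4$.
\end{thm}

\section{Preliminaries}

\subsection{Notation}\label{sec: notation}
The set $S$ contains the infinite places and the places above $6$, and is so large that $\CO_S$ is a principal ideal domain. Ideals are ideals of $\CO_S$. The letter $\fp$ denotes a prime outside $S$, with norm $q$ and uniformizer $\varpi$, and $\fa$ is always squarefree. Let $\omega(\fa)$ be the number of prime factors of $\fa$, and put $\iota(\fa)=\prod_{\fp\mid\fa}(q+1)$. Then $\sum_{|\fa|\leqslant A}\iota(\fa)\ll A^2$. Implied constants may depend on $F$, $S$ and $\varepsilon$.

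A number $t>0$ is identified with the idele of norm $t$ which is $t^{1/d}$ at each infinite place and $1$ elsewhere. Fix a fundamental domain $\CD$ for $\CO_S^{\times3}$ in $F_S^\times$ which is stable under these scalars, and such that $\CD_1=\{J\in\CD:1\leqslant|J|_S<2\}$ is relatively compact with boundary of measure zero. Each class in $F^\times/F^{\times 3}$ has a unique representative $J\in\CD$ with $v_\fp(J)\in\{0,\pm1\}$ for all $\fp$. We call it \emph{reduced}. For reduced $J$,
\[
|J|_S=|\fb(J)|/|\fa(J)|,\qquad \RN d_{L/F}=\big(\kappa\,|\fa(J)\fb(J)|\big)^2,
\]
where $\kappa$ depends only on the class of $J$ in the finite group $F_S^\times/F_S^{\times3}$. Two classes define isomorphic fields exactly when they are equal or inverse, and inversion exchanges $\fa$ and $\fb$.

\subsection{Binary Quartic Forms and Class Groups}
Let $V$ be the space of forms $f=\sum_k\binom4k f_kx^{4-k}y^k$. The group $G=\PGL_2$ acts on the right by substitution, divided by $\det^2$. The invariants are
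\[
I(f)=f_0f_4-4f_1f_3+3f_2^2,\qquad J(f)=-\tfrac14\det(f_{i+j})_{0\leqslant i,j\leqslant2}.
\]
Let $C=\{f\neq0:I(f)=0\}$. On $C$, the discriminant of $f$ is $J(f)^2$ times an $S$-unit. We call $f\in C(F)$ \emph{generic} if $J(f)\neq0$ and $f$ has no linear factor over $F$.

For $J\ne0$, the form $f_J=4x(Jx^3+y^3)$ lies in $C$ and has invariant $J$. We recall the following classical facts (see \cite{BS}). Over $\overline F$, the forms in $C$ with invariant $J$ make up one orbit. The stabilizer $M_J$ of $f_J$ is a Klein four-group, acting simply transitively on the roots. As a Galois module, $M_J$ is the kernel of the norm $\mathrm{Res}_{L/F}\mu_2\to\mu_2$, where $L=F[X]/(X^3-J)$. Hence, over any extension $F'$ of $F$, the orbits with invariant $J$ correspond bijectively to
\[
\ker\big(H^1(F',M_J)\to H^1(F',G)\big),
\]
and the zero class corresponds to the forms with a linear factor.

Let $\Sel(J)\subset H^1(F,M_J)$ be the group of classes unramified at all finite places. Since $3$ is odd, $\mathrm{Res}_{L/F}\mu_2=\mu_2\oplus M_J$. At the infinite places $H^1(F_v,M_J)=0$. So Shapiro's lemma and class field theory give $|\Sel(J)|=h(J)$. We take this as the definition of $h(J)$ when $J$ is a cube.

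\begin{lem}\label{lem: obstruction}
Let $v$ be finite. If $v$ is not exceptional for $J$, then $H^1_\ur(F_v,M_J)$ has trivial image in $H^1(F_v,G)$. If $v$ is exceptional, then $H^1_\ur(F_v,M_J)$ has order $2$, and its nonzero element has nontrivial image.
\end{lem}

\begin{proof}
Over $F_v(\sqrt[3]J)$, a diagonal substitution takes $f_J$ to a multiple of $x(y^3-x^3)$. In the coordinate $z=y/x$, the involutions in the stabilizer of this form are $z\mapsto(z+2)/(z-1)$ and its conjugates under multiplication by cube roots of unity. The matrix $U$ of this involution has $\det U=-3$ and $U^2=3$. Therefore all points of the preimage $\widetilde M$ of $M_J$ in $\SL_2$ are defined over $F_v(\sqrt{-3},\sqrt[3]J)$, which is the splitting field of $M_J$.

If inertia acts trivially on $M_J$, it thus acts trivially on $\widetilde M$. An unramified cocycle lifts to $\widetilde M$, by lifting its value at Frobenius, and $H^1(F_v,\SL_2)$ is trivial. If the image of inertia has order divisible by $3$, then $H^1_\ur=0$. In the remaining case, the image of inertia has order $2$. This happens exactly when $J$ is a cube and $F_v(\sqrt{-3})/F_v$ is ramified, that is, when $v$ is exceptional. The nonzero unramified class then sends Frobenius to $U$. Its image is the quaternion algebra defined by the unramified quadratic extension and the element $3$, which is nonsplit because $v(3)$ is odd.
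\end{proof}

A local class is \emph{admissible} if it is unramified and has trivial image in $H^1(F_v,G)$. Let $\Sel^0(J)\subset\Sel(J)$ be the subgroup of classes admissible at every place. Suppose that $J$ has $r$ exceptional places. Then $\Sel^0(J)$ has index at most $2^r$. If $r\leqslant1$, it equals $\Sel(J)$, by the reciprocity law for the Brauer group. By the Hasse principle for $G$, its nonzero elements correspond to distinct generic $G(F)$-orbits. Since $|H^1_\ur|=|H^0|$, we have
\begin{equation}\label{eq: mass}
\frac{\#\{\text{admissible classes at }v\}}{|M_J(F_v)|}=
\begin{cases}1,& v\text{ finite and not exceptional},\\ 1/2,& v\text{ exceptional or real},\\ 1/4,& v\text{ complex}.\end{cases}
\end{equation}

\subsection{The Orthogonal Group}
Let $H$ be the split group $\mathrm{SO}(V,I)$, which contains $G$. Let $W$ be the space of binary cubic forms $c=\sum_kc_kx^{3-k}y^k$. It has an alternating form which $\GL_2$ preserves up to $\det^3$. The five-dimensional constituent of $\wedge^2W$, twisted by the inverse of the similitude character $\nu$, is isomorphic to $V$. This identifies $H$ with $\mathrm{PGSp}(W)$.

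The line of $x^4$ corresponds to that of $x^3\wedge x^2y$, and the isotropic planes of $V$ are the planes $\Pi_c=c\wedge c^\perp$. For example, $\Pi_{x^3}=\langle x^4,x^3y\rangle$ and $\Pi_{x^2y}=\langle x^4,xy^3\rangle$. Hence, for linear forms $\ell$ and $\ell'$,
\begin{equation}\label{eq: divisible}
\text{every form in $\Pi_{\ell^2\ell'}$, and every form orthogonal to $\ell^4$, is divisible by $\ell$.}
\end{equation}

For $f\in V(F)$ and $h\in H(\BA)$, let $\|fh\|$ be the product over all places of the maximum norms of $fh$. Define $\|ch\|$ for $c\in W(F)$ in the same way, with the extra factor $|\nu(h)|^{-1/2}$, and likewise on exterior squares. Then
\begin{equation}\label{eq: wedge}
\|(x^4\wedge x^3y)h\|\asymp\|x^3h\|^2,\qquad \|(x^3\wedge x^2y)h\|\asymp\|x^4h\|.
\end{equation}
For independent vectors $w,w'$ in either space and $s>2$, the Iwasawa decomposition in the plane they span gives
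\begin{equation}\label{eq: rank one}
\int_\BA\|(w'+uw)h\|^{-s}du\ll_s\|wh\|^{s-2}\,\|(w\wedge w')h\|^{1-s}.
\end{equation}

Let $t_\fp\in H(F_\fp)$ multiply $f_0,\dots,f_4$ by $\varpi,1,1,1,\varpi^{-1}$. On $W$, it multiplies $c_0,\dots,c_3$ by $\varpi,\varpi,1,1$. Put $t_\fa=\prod_{\fp\mid\fa}t_\fp$. For primitive $c\in W(\CO_\fp)$,
\begin{equation}\label{eq: cubic height}
\|ct_\fp\|_\fp=\begin{cases}q^{-1/2},& x^2\text{ divides }c\text{ modulo }\fp,\\ q^{1/2},&\text{otherwise}.\end{cases}
\end{equation}

\subsection{Measures and Equidistribution}
Write $[G]=G(F)\backslash G(\BA)$. We use the Tamagawa measures on $G(\BA)$ and $\BA$, factored so that $G(\CO_\fp)$ and $\CO_\fp$ have volume $1$. Thus $\vol[G]=2$. Define a measure on $C(F_v)$ by
\begin{equation}\label{eq: measure}
\int\Phi\,df=\int_{F_v^\times}\ \sum_{f}\frac1{|M_J(F_v)|}\int_{G(F_v)}\Phi(fg)\,dg\,dJ,
\end{equation}
where $f$ runs over the orbits with invariant $J$. The underlying volume form is $G$-invariant and homogeneous of degree $3$. So is the Leray form on $C$, and the two are proportional because $G\times\GL_1$ is transitive on $\{J\neq0\}$. Hence the product of the measures \eqref{eq: measure} is the Tamagawa measure on $C(\BA)$.

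The following two results are quoted from the literature.

\begin{lem}\label{lem: HL}
Let $\Psi$ be a function on $C(\BA)$ whose factor at almost every $\fp$ is the indicator function of the primitive vectors, and whose remaining factor is compactly supported and Riemann integrable. As $T\to\infty$,
\[
\sum_{f\in C(F)}\Psi(T^{-1}fh)=T^3\int\Psi\,df+o(T^3),
\]
uniformly for $h$ in compact subsets of $H(F)\backslash H(\BA)$.
\end{lem}

This is the Hardy--Littlewood formula for a nonsingular quadratic form in five variables over $F$, with fixed congruence conditions \cite{Sk,FM}, followed by M\"obius inversion. The uniformity comes from approximating $\Psi$ above and below by continuous functions.

\begin{lem}\label{lem: nondiv}
For each $\varepsilon>0$, there is a compact set $\Omega\subset H(F)\backslash H(\BA)$ such that $\vol\{g\in[G]:gt_\fa\notin\Omega\}\leqslant\varepsilon$ for all $\fa$.
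\end{lem}

Indeed, modulo a fixed compact open subgroup of the finite adelic points, $[G]t_\fa$ is a finite union of closed orbits of $G(F_\infty)^\circ$ in finitely many fixed arithmetic quotients. This group is semisimple without compact factors, and has finite centralizer in $H(F_\infty)$. The invariant probability measures on the closed orbits of such a group are uniformly tight, by the theorem of Dani and Margulis \cite{DM}; see \cite[Appendix B]{EMV}.

\section{A Local Lemma and a Divisor Lemma}

\subsection{Local Multiplicities}
For $i=0,1$, let $\Lambda_\fp^i$ be the set of $f\in C(F_\fp)$ such that $ft_\fp^i$ is primitive in $\CO_\fp^5$. It is stable under $\Gamma^i_\fp$, where $\Gamma_\fp^0=G(\CO_\fp)$, and $\Gamma_\fp^1$ is the subgroup of index $q+1$ that fixes the line of $x$ modulo $\fp$. For $J(f)\neq0$, put
\[
w_\fp^i(f)=\#\{g\in G(F_\fp)/\Gamma_\fp^i: fg\in\Lambda_\fp^i\},\qquad j=v_\fp(J(f))+i.
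\]
Note that $w_\fp^i(f)=0$ unless $j\geqslant0$. We call $(i,j)$ the \emph{state} at $\fp$. The states $(0,0)$, $(0,1)$, $(1,0)$ are \emph{good}, and the others are \emph{bad}.

\begin{lem}\label{lem: local}
In a good state, $w_\fp^i(f)$ is $1$ if the class of $f$ is unramified, and $0$ otherwise. In every state,
\[
w_\fp^i(f)\ll(j+1)\,q^{\lfloor(j+2i)/6\rfloor}.
\]
\end{lem}

\begin{proof}
Embed the tree $\CT$ of $G(F_\fp)$ in the tree of a splitting field of $f$, with the metric for which the edges of $\CT$ have length $1$. The cross-ratio $\lambda$ of the roots satisfies $\lambda^2-\lambda+1=0$, so $\lambda$ and $1-\lambda$ are units. The convex hull of the roots is therefore a star, made of four rays issuing from one point $\xi$.

Let $z=g\Gamma_\fp^0$ be a vertex of $\CT$. Let $r_2$ be its distance to the star, and $r_1$ the distance from its projection to $\xi$. For a primitive multiple of $fg$, the valuation of the discriminant is twice the sum, over the six pairs of roots, of the lengths shared by the two rays from $z$ to these roots. Three of these lengths are $r_2$, and three are $r_1+r_2$. It follows that
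\[
\rho(z):=r_1+2r_2=\log_q\|fg\|_\fp+\tfrac13v_\fp(J(f)).
\]
A vertex with $\rho(z)\leqslant\rho$ lies within distance $\rho/2$ of the part of the star where $r_1\leqslant\rho$. If $\CT$ misses the star, all paths from $\CT$ to the star leave $\CT$ at the same point. In either case, $z$ lies within distance $\lfloor\rho/2\rfloor$ of one of $O(\rho+1)$ vertices of $\CT$. So there are $O((\rho+1)q^{\lfloor\rho/2\rfloor})$ such $z$.

For $i=0$, we are counting the vertices with $\rho(z)=j/3$. For $i=1$, a coset $g\Gamma_\fp^1$ is an oriented edge. At its first endpoint the form is $fg$. At its second, the coefficients of $fg$ are multiplied by $\varpi^2,\varpi,1,\varpi^{-1},\varpi^{-2}$. If $fg\in\Lambda^1_\fp$, both forms have norm at most $q$, and both endpoints have $\rho\leqslant(j+2)/3$. This proves the bound.

In the state $(0,0)$ we need $z=\xi$, so $w\leqslant1$. An integral form with unit discriminant has unramified class. Conversely, every unramified class has such a representative, by Lang's theorem.

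In the other two good states, inertia acts on $M_J$ through a group of order $3$. Thus $H^1(F_\fp,M_J)=0$, and the only orbit is that of $f_J\in\Lambda_\fp^i$. Since $\rho(z)$ is at least the distance from $z$ to $\xi$, at most one vertex has $\rho=1/3$, and at most one edge has $\rho\leqslant2/3$ at both ends. The orientation of the edge is also determined. For in the state $(1,0)$, a form in $\Lambda^1_\fp$ has $\varpi f_0$ and $f_3$ units. Its reduction has a quadruple root at the first endpoint, but not at the second.
\end{proof}

\subsection{Divisors of Discriminants of Cubic Forms}
Let $\mathcal W$ be the set of lines in $W(F)$ spanned by forms of nonzero discriminant. For $c\in\mathcal W$ and $g\in G(\BA)$, let $\fd(cg)$ be the product of the $\fp$ at which a primitive multiple of $cg_\fp$ has a multiple root modulo $\fp$. The product formula for the discriminant gives $|\fd(cg)|\ll\|cg\|^4$.

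\begin{lem}\label{lem: divisor}
For $R>0$, we have
\[
M(R):=\int_{[G]}\ \sum_{c\in\mathcal W,\ \|cg\|\leqslant R}2^{\omega(\fd(cg))}\,dg\ll R^4\big(\log(2+R)\big)^{19/10}.
\]
\end{lem}

\begin{proof}
We start with an inequality of the type found in \cite{La,Mu}: for squarefree $\fd$,
\begin{equation}\label{eq: Landreau}
2^{\omega(\fd)}\ll\sum_{\fk\mid\fd,\ |\fk|\leqslant|\fd|^{1/4}}(19/10)^{\omega(\fk)}.
\end{equation}
To prove it, let $n=\omega(\fd)$, $\theta=6/25$ and $k=\lfloor\theta n\rfloor$. The mean of $\log|\fk|$ over the divisors with $k$ prime factors is at most $\theta\log|\fd|$. So at least $1/25$ of these divisors have $|\fk|\leqslant|\fd|^{1/4}$. Moreover, $\binom nk(19/10)^k\gg2^n$ by Stirling's formula, because $\theta^{-\theta}(1-\theta)^{\theta-1}(19/10)^\theta>2.02$.

By \eqref{eq: Landreau}, it suffices to prove, for squarefree $\fk$ with $|\fk|\ll R$, that
\begin{equation}\label{eq: level}
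\int_{[G]}\#\{c\in\mathcal W:\|cg\|\leqslant R,\ \fk\mid\fd(cg)\}\,dg\ll\frac{R^4}{|\fk|}\sum_{\fe\mid\fk}\frac1{|\fe|}.
\end{equation}
Take $g$ in a Siegel set with all components outside $S$ in $G(\CO_\fp)$. Its diagonal part is $y\mapsto ty$, with $t\gg1$, and the measure is $t^{-1}d^\times t$. By the $S$-unit theorem, each $c$ has a representative which is primitive outside $S$ and has coordinates in a fixed fractional ideal of $\CO_F$, with every conjugate of $c_k$ of size $\ll(Rt^{3/2-k})^{1/d}$. As the discriminant is nonzero, $(c_2,c_3)\neq(0,0)$.

Given $(c_2,c_3)$, the discriminant vanishes modulo $\fp$ for exactly $q$ residues of $(c_0,c_1)$, unless $\fp$ divides both $c_2$ and $c_3$. The ranges of $c_0$ and $c_1$ have volume $\gg|\fk|$. So the number of pairs $(c_0,c_1)$ is
\[
\ll R^2t^2|\fk|^{-1}\sum_{\fe\mid(\fk,c_2,c_3)}|\fe|.
\]
There is no nonzero pair $(c_2,c_3)$ divisible by $\fe$ unless $t\ll R^2/|\fe|^2$. In that range, their number is $\ll Rt^{-1/2}|\fe|^{-1}+R^2t^{-2}|\fe|^{-2}$. Integration over $t$ gives \eqref{eq: level}.
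\end{proof}

\section{Proof of Theorem \ref{thm: box}}

\subsection{Points on the Quadric}
Let $N$ be the unipotent radical of the Borel subgroup of $H$ that stabilizes the flag $\langle x^4\rangle\subset\langle x^4,x^3y\rangle$. By reduction theory \cite{Bo}, each $h\in H(\BA)$ can be written, in a measurable way, as $h=\gamma nak$. Here $\gamma\in H(F)$, the elements $n\in N(\BA)$ and $k$ lie in fixed compact sets, and $a$ multiplies $f_0,\dots,f_4$ by
\[
\mu_1,\ \mu_2,\ 1,\ \mu_2^{-1},\ \mu_1^{-1},\qquad 0<\mu_1\ll\mu_2\ll1.
\]
Conjugation by $a^{-1}$ takes any compact subset of $N(\BA)$ into a compact set independent of $h$.

Put $e=x^4\gamma^{-1}$, $c=x^3\gamma^{-1}$ and $\lambda=(\mu_1\mu_2)^{1/2}$. Then $e\in\Pi_c$, and
\begin{equation}\label{eq: minima}
\|eh\|\asymp\mu_1,\quad\|ch\|\asymp\lambda,\quad\mu_1\ll\lambda\ll\mu_2,\quad\|fh\|\gg\mu_2\ \text{ for }f\in V(F)\smallsetminus Fe.
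\end{equation}
Define
\[
\beta(h)=\begin{cases}\lambda^{-2},& c\in\mathcal W,\\ \mu_2^{1/2}\mu_1^{-1},& c\notin\mathcal W\text{ and $e$ is not a multiple of a fourth power},\\ 0,&\text{otherwise}.\end{cases}
\]

\begin{lem}\label{lem: count}
For $T\geqslant1$, the number of lines spanned by generic forms $f$ with $\|fh\|\leqslant T$ is $\ll T^3+T^{5/2}\beta(h)$.
\end{lem}

\begin{proof}
Scale $f$ so that the last nonzero coordinate of $f\gamma$ is $1$. Then $f\gamma$ lies in one of the affine spaces
\[
X_k=\{f\in C:f_k=1,\ f_l=0\text{ for }l>k\},\qquad k=0,1,3,4,
\]
each of which is an $N$-orbit. For $n'$ in a compact set that covers $N(F)\backslash N(\BA)$, we have $\|fh\|\asymp\|f\gamma n'a\|$. Averaging over $n'$ and unfolding, we see that the number of $f$ with $f\gamma\in X_k$ is
\begin{equation}\label{eq: volume}
\ll\vol\{z\in X_k(\BA):\|za\|\ll T\}.
\end{equation}

For $k=1,3,4$, the local factors of $\int_{X_k(\BA)}\|z\|^{-s}dz$ outside $S$ are given by the Gindikin--Karpelevich formula. They are, respectively,
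\[
\frac{\zeta_\fp(s-1)}{\zeta_\fp(s)},\qquad\frac{\zeta_\fp(s-1)\zeta_\fp(2s-3)}{\zeta_\fp(s)\zeta_\fp(2s-2)},\qquad\frac{\zeta_\fp(s-2)\zeta_\fp(2s-3)}{\zeta_\fp(s)\zeta_\fp(2s-2)}.
\]
The factors in $S$ converge for $\mathrm{Re}\,s>1$, $3/2$ and $2$, respectively. The first and third products have simple poles at $s=2$ and $s=3$, and we apply the Wiener--Ikehara theorem to them. The second converges at $s=5/2$. Hence $\vol\{\|z\|\leqslant Z\}$ is $O(Z^2)$, $O(Z^{5/2})$ and $O(Z^3)$, respectively. After rescaling the coordinates, \eqref{eq: volume} is bounded in the three cases by
\[
\frac{\mu_2}{\mu_1}\Big(\frac T{\mu_2}\Big)^2=\frac{T^2}{\lambda^2},\qquad\frac{(T\mu_2)^{5/2}}{\mu_1\mu_2^2}=\frac{T^{5/2}\mu_2^{1/2}}{\mu_1},\qquad\frac{(T\mu_1)^3}{\mu_1^3}=T^3.
\]

The space $X_0$ is a single point. The forms with $k=1$ lie in $\Pi_c$, so by \eqref{eq: divisible} none is generic unless $c\in\mathcal W$. The forms with $k=3$ are orthogonal to $e$, so none is generic if $e$ is a multiple of a fourth power. Since $\mu_2^{1/2}\mu_1^{-1}\ll\lambda^{-2}$, the lemma follows.
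\end{proof}

\subsection{The Mean Value of $\beta$}

\begin{prop}\label{prop: beta}
Let $\Delta(\fa)=\iota(\fa)\int_{[G]}\beta(gt_\fa)\,dg$. For $A\geqslant1$,
\[
\sum_{|\fa|\leqslant A}\Delta(\fa)\ll A^2(\log2A)^{19/20}.
\]
\end{prop}

\begin{proof}
Write $h=gt_\fa$. We distinguish three cases, according to the form $c$.

\emph{Case 1: $c\in\mathcal W$.} For $Z\ll1$, let
\[
D(Z)=\sum_{|\fa|\leqslant A}\iota(\fa)\int_{[G]}\#\{c\in\mathcal W:\|cgt_\fa\|\leqslant Z\}\,dg.
\]
The factor $\iota(\fa)$ amounts to summing over the translates of $g$ by $\prod_{\fp\mid\fa}\Gamma^0_\fp/\Gamma^1_\fp$. At each $\fp$, the first alternative in \eqref{eq: cubic height} occurs for at most one coset, and only if $\fp\mid\fd(cg)$. Write $\fa=\fa_1\fa_2$ according to the two alternatives. Then $\fa_1\mid\fd(cg)$ and
\[
\|cg\|\leqslant Z(|\fa_1|/|\fa_2|)^{1/2}\leqslant ZA^{1/2}/|\fa_2|.
\]
With $\mathcal L=(\log2A)^{19/10}$, Lemma \ref{lem: divisor} gives
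\[
D(Z)\leqslant\sum_{\fa_2}\iota(\fa_2)\,M\big(ZA^{1/2}/|\fa_2|\big)\ll Z^4A^2\mathcal L.
\]
Bound $\beta=\lambda^{-2}$ by $\mathcal L^{1/2}$ when $\lambda\geqslant\mathcal L^{-1/4}$, and divide the range $\lambda<\mathcal L^{-1/4}$ dyadically. The total contribution is $\ll A^2\mathcal L^{1/2}$.

In the other two cases, we show that the integral of $\beta(gt_\fa)$ is $O(1)$ for each $\fa$. The group $G(F)$ is transitive on pairs of distinct lines $(\ell,\ell')$ of linear forms, and the stabilizer of $(x,y)$ is the diagonal torus. So a sum over such pairs unfolds to an integral over
\[
g=(y\mapsto y+ux)\cdot(y\mapsto zy)\cdot k,\qquad dg=t^{-1}\,du\,d^\times z\,dk,\qquad t=|z|,
\]
with $u\in\BA$, $z\in F^\times\backslash\BA^\times$, and $k$ in the standard maximal compact subgroup. In these coordinates,
\[
P:=\|x^4h\|\asymp t^{-2}m(k),\qquad Q:=\|x^3h\|^2\asymp t^{-3}m(k),
\]
where $m(k)=\prod_{\fp\mid\fa}m_\fp(k_\fp)$, and $m_\fp$ equals $q^{-1}$ on $\Gamma_\fp^1$ and $q$ elsewhere. The mean of $m_\fp^{-1}$ over $G(\CO_\fp)$ is exactly $1$. By Jensen's inequality,
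\begin{equation}\label{eq: Jensen}
\int m(k)^{-\sigma}dk\ll1,\qquad0\leqslant\sigma\leqslant1.
\end{equation}

\emph{Case 2: $c$ is a multiple of $\ell^3$.} We may assume that $e$ is a multiple of $\ell^3\ell'$ with $\ell'\neq\ell$. By \eqref{eq: minima}, $\|\ell^3h\|\ll1$ and
\[
\beta=\lambda\mu_1^{-3/2}\ll\lambda^2\mu_1^{-5/2}\asymp\|\ell^3h\|^2\,\|\ell^3\ell'h\|^{-5/2}.
\]
Sum this over $(\ell,\ell')$ and unfold. By \eqref{eq: wedge} and \eqref{eq: rank one}, the integral over $u$ is $\ll Q\cdot P^{1/2}Q^{-3/2}\asymp t^{1/2}$. The condition $Q\ll1$ means that $t\gg m^{1/3}$. So the integral over $t$ is $\ll m^{-1/6}$.

\emph{Case 3: $c$ is a multiple of $\ell^2\ell'$ with $\ell'\neq\ell$.} We may assume that $\ell^4\notin Fe$. By \eqref{eq: minima},
\[
\beta=\mu_2^{3/2}\lambda^{-2}\ll\mu_2^2\lambda^{-5/2}\ll\min\{1,\|\ell^4h\|\}^2\,\|\ell^2\ell'h\|^{-5/2}.
\]
The integral over $u$ is now
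\[
\ll\min\{1,P\}^2Q^{1/4}P^{-3/2}\asymp\min\{1,t^{-2}m\}^2\,t^{9/4}m^{-5/4}.
\]
Its integral against $t^{-1}d^\times t$ is $\ll m^{-5/8}$.

In both cases, \eqref{eq: Jensen} completes the proof.
\end{proof}

\subsection{Conclusion}\label{sec: unfold}
Let $\phi$ be a bounded nonnegative function on $C(F_S)$, with compact support in $\{J\neq0\}$, and let $O(f)=\int_{G(F_S)}\phi(fg)\,dg$. With $i=v_\fp(\fa)$, put
\[
\Phi_\fp=\vol(\Gamma_\fp^i)^{-1}\mathbf 1_{\Lambda_\fp^i},\qquad\Phi=\phi\otimes\bigotimes_\fp\Phi_\fp.
\]
Unfolding gives
\begin{equation}\label{eq: unfold}
\int_{[G]}\sum_{f\text{ generic}}\Phi(T^{-1}fg)\,dg=\sum_{\text{generic orbits }f}\frac{O(T^{-1}f)}{|M_{J(f)}(F)|}\prod_\fp w_\fp^i(f).
\end{equation}
If $\Phi(T^{-1}fg)\neq0$, then $\|fgt_\fa\|\ll T$. Each line contains only $O(1)$ such $f$, since their ratios are $S$-units in a fixed compact set. By Lemma \ref{lem: count}, for $T\geqslant1$,
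\begin{equation}\label{eq: pointwise}
\sum_{f\text{ generic}}\Phi(T^{-1}fg)\ll\iota(\fa)\big(T^3+T^{5/2}\beta(gt_\fa)\big).
\end{equation}

Choose $\phi$ continuous and such that $O(f)\geqslant1$ whenever $J(f)\in\overline{\CD_1}$. This is possible, because the orbits of these $f$ all meet a fixed compact set. By Lemma \ref{lem: local}, every nonzero element of $\Sel^0(J)$ contributes $\gg1$ to \eqref{eq: unfold}, provided that $J$ is reduced, $\fa(J)=\fa$ and $T^3\leqslant|J|_S<2T^3$. There are $O(|\fa|T^3)$ such $J$, and $h(J)\ll|\Sel^0(J)|$. Summing over dyadic values of $T^3$, we obtain
\begin{equation}\label{eq: fixed a}
\sum_{\substack{J\text{ reduced},\ \fa(J)=\fa\\1\leqslant|J|_S\leqslant Y}}h(J)\ll\iota(\fa)Y+\Delta(\fa)Y^{5/6}.
\end{equation}

In Theorem \ref{thm: box}, we may replace $J$ by $J^{-1}$ and so assume that $|\fa(J)|\leqslant|\fb(J)|$. For $A'\leqslant|\fa|<2A'$, apply \eqref{eq: fixed a} with $Y=B/A'$, and then Proposition \ref{prop: beta}. The sum over dyadic $A'\leqslant A$ gives the theorem. The trivial class $J$ may be included in it without affecting the bound. \qed

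\medskip
In particular, for $X\geqslant2$ and $0<\eta<1/2$, a dyadic decomposition gives
\begin{equation}\label{eq: hyperbola}
\sum_{|\fa(J)\fb(J)|\leqslant X}h(J)\ll X\log X,
\end{equation}
\begin{equation}\label{eq: balanced}
\sum_{\substack{|\fa(J)\fb(J)|\leqslant X\\ |\fb(J)|\geqslant|\fa(J)|\geqslant X^{1/2-\eta}}}h(J)\ll\eta X\log X+X(\log X)^{19/20}.
\end{equation}

\section{Proof of Theorem \ref{thm: main}}

\subsection{First Reductions}
Fix a class $\sigma\in F_S^\times/F_S^{\times3}$. It determines $\kappa$ and the number $r$ of exceptional places. Let $\CJ(\fa,Y)$ be the set of reduced $J\in\sigma$ with $\fa(J)=\fa$ and $Y\leqslant|J|_S<2Y$. Count lattice points in $\fa^{-1}$, and sieve for $J\fa$ to be squarefree and prime to $\fa$. This gives
\begin{equation}\label{eq: number of J}
\#\CJ(\fa,Y)=Y\,\vol(\CD_1\cap\sigma)\prod_{\fp\mid\fa}(q-1)\prod_{\fp\nmid\fa}(1-q^{-2})+o(|\fa|Y)
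\end{equation}
as $Y\to\infty$. The estimate is uniform in $\fa$, the error being $O(2^{\omega(\fa)}(|\fa|Y)^{1-\delta})$ for some $\delta>0$.

\begin{prop}\label{prop: shell}
Fix $\eta>0$. Let $A\geqslant 1$ and $Y\geqslant A^\eta$, and let $Y_\fa\in[Y,4Y]$ be given for each $\fa$ with $A\leqslant|\fa|<2A$. As $Y\to\infty$,
\[
\sum_{A\leqslant|\fa|<2A}\ \sum_{J\in\CJ(\fa,Y_\fa)}\big(|\Sel^0(J)|-1-2^{1-d-r}\big)=o(A^2Y).
\]
\end{prop}

Let us deduce Theorem \ref{thm: main}. Apart from the extensions with $|\fa|=|\fb|$, which are negligible by \eqref{eq: balanced}, each pure cubic extension comes from exactly one reduced $J$ with $|J|_S>1$. The condition $\RN d_{L/F}\leqslant X^2$ reads $|J|_S\leqslant X/\kappa|\fa|^2$. By \eqref{eq: number of J} and \eqref{eq: hyperbola}, the number of such $J$ in $\sigma$ is $\asymp X\log X$.

By \eqref{eq: balanced}, the terms with $|\fa|\geqslant X^{1/2-\eta}$ contribute $(O(\eta)+o(1))X\log X$. Among the other terms, those with $|J|_S\leqslant2^{-k}X/\kappa|\fa|^2$ contribute $(O(2^{-k})+o(1))X\log X$, by \eqref{eq: fixed a} and Proposition \ref{prop: beta}. What remains is a union of $O(k\log X)$ ranges of the kind in Proposition \ref{prop: shell}, each with $A^2Y\ll X$. Recall that $h(J)=|\Sel^0(J)|$ for $r\leqslant1$. Letting $X\to\infty$, and then $k\to\infty$ and $\eta\to0$, we obtain the mean value $1+2^{1-d-r}$ in each class $\sigma$, and hence the theorem.

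It remains to prove Proposition \ref{prop: shell}. From now on, implied constants may depend on $\eta$.

\subsection{Asymptotic of the Weighted Count}
Choose $\phi$ so that $O(f)$ is $1$ if $J(f)\in\CD_1\cap\sigma$ and $f$ is admissible at all places of $S$, and is $0$ otherwise. To do so, take the continuous function of \S\ref{sec: unfold}, divide it by its own orbital integral, and multiply by the indicator function of these conditions. The result is Riemann integrable.

Let $P$ be a large parameter. Define $\Phi$ as before, but for $q\leqslant P$ multiply $\Phi_\fp$ by the indicator function of the good states. Let $R(\fa)$ be the integral in \eqref{eq: unfold} for this $\Phi$, with $T^3=Y_\fa$. By Lemma \ref{lem: local},
\begin{equation}\label{eq: good and bad}
R(\fa)=\sum_{J\in\CJ(\fa,Y_\fa)}\big(|\Sel^0(J)|-1\big)+R_{\mathrm{bad}}(\fa),
\end{equation}
where $R_{\mathrm{bad}}(\fa)$ collects the orbits in a bad state at some prime, necessarily of norm greater than $P$. Here we have used that $M_J(F)$ is trivial when $J$ is not a cube.

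We first compute $\int\Phi\,df$ from \eqref{eq: measure} and \eqref{eq: mass}. The factor at $S$ is $2^{-d-r}\vol(\CD_1\cap\sigma)$. At $\fp$, the good states contribute $1-q^{-2}$ if $i=0$, and $q-1$ if $i=1$. By Lemma \ref{lem: local}, the bad states add $O(q^{-2})$ and $O(1)$, respectively. Comparing with \eqref{eq: number of J} and summing over $\fa$, we get
\begin{equation}\label{eq: main term}
\sum_\fa Y_\fa\int\Phi\,df=2^{-d-r}\sum_\fa\#\CJ(\fa,Y_\fa)+\big(O(P^{-1})+o(1)\big)A^2Y.
\end{equation}

Next, $\Phi(f)=\iota(\fa)\Psi(ft_\fa)$, where $\Psi$ is as in Lemma \ref{lem: HL}. The function $\Psi$ depends only on which primes of norm at most $P$ divide $\fa$, so only finitely many $\Psi$ occur. Take $\Omega$ from Lemma \ref{lem: nondiv}. By \eqref{eq: pointwise}, the $g$ with $gt_\fa\notin\Omega$ contribute
\[
\ll\varepsilon\,\iota(\fa)Y+\Delta(\fa)Y^{5/6}
\]
to $R(\fa)$. The sum of the last term over $\fa$ is $o(A^2Y)$, by Proposition \ref{prop: beta} and the hypothesis $Y\geqslant A^\eta$. For the other $g$, Lemma \ref{lem: HL} evaluates the sum over all $f\in C(F)$ as $Y_\fa\int\Phi\,df+o(\iota(\fa)Y)$.

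We must remove the forms that are not generic. If such an $f$ occurs, then $fg_\fp$ has a linear factor over $F_\fp$ for every $\fp$. For $\fp\nmid\fa$ with $q\leqslant P$, this condition multiplies the local integral of $\Phi_\fp$ by at most $5/6$. Indeed, the mean of $1/|M_J(F_\fp)|$ over the units $J$ is at most $3/4$, and the state $(0,1)$ has relative mass $1/(q+1)\leqslant1/6$. Apply Lemma \ref{lem: HL} once more, with these conditions inserted in $\Psi$. If $\pi(P)$ denotes the number of $\fp$ with $q\leqslant P$, then the forms that are not generic contribute, after summation over $\fa$,
\[
\ll\Big((5/6)^{\pi(P)}\prod_{q\leqslant P}\big(1+O(1/q)\big)+o(1)\Big)A^2Y.
\]

Since $\vol[G]=2$ and $\varepsilon$ is arbitrary, \eqref{eq: main term} now yields
\begin{equation}\label{eq: R asymptotic}
\sum_\fa R(\fa)=2^{1-d-r}\sum_\fa\#\CJ(\fa,Y_\fa)+\big(O(P^{-1})+o(1)\big)A^2Y.
\end{equation}

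\subsection{Bound for the Bad Orbits}
Put $B=AY$. We claim that
\begin{equation}\label{eq: bad}
\sum_\fa R_{\mathrm{bad}}(\fa)\ll\big(P^{-1/10}+o(1)\big)AB.
\end{equation}

The \emph{pattern} of a bad orbit $f$ is the list of its bad primes with their states $(i,j)$. Taking products over the bad primes, set
\[
\fa_1=\prod\fp^i,\qquad\fb_1=\prod\fp^j,\qquad\fr=\fa_1\fb_1,\qquad\fq_\pm=\prod_{j-i\equiv\pm1\ (\mathrm{mod}\ 3)}\fp.
\]
The ideal $\fr$ is squarefull, has norm greater than $P$, and comes from at most $2^{\omega(\fr)}$ patterns. Let $\fq$ be the product of the primes in the state $(0,2)$, and write $\fr=\fq^2\fr'$. Note that $\fq\mid\fq_-$.

Let $J_0$ be the reduced representative of $J(f)$. Together with the pattern, it determines $\fa$ and $J(f)$. With $A_1=A|\fq_-|/|\fa_1|$ and $B_1=B|\fq_+|/|\fb_1|$, we have
\[
\fq\mid\fa(J_0),\qquad|\fa(J_0)|\asymp A_1,\qquad|\fb(J_0)|\asymp B_1.
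\]
The class of $f$ is unramified away from the bad primes. So at most $16^{\omega(\fr)}h(J_0)$ orbits have a given pattern and a given $J_0$. By Lemma \ref{lem: local}, their total weight in \eqref{eq: unfold} is $\ll w\,h(J_0)$, where
\[
w=|\fr|^\varepsilon\prod q^{\lfloor(j+2i)/6\rfloor}.
\]
In every bad state other than $(0,2)$, we have
\[
\lfloor(j+2i)/6\rfloor+\mathbf 1_{j\not\equiv i\ (\mathrm{mod}\ 3)}\leqslant(i+j)/3.
\]
This is clear for $j\geqslant6$, and is checked directly for $j\leqslant5$. Consequently,
\begin{equation}\label{eq: cost}
wA_1B_1\ll AB\,|\fr|^\varepsilon|\fq|^{-1}|\fr'|^{-2/3}.
\end{equation}

Put $Z=Y^{1/100}$, and suppose first that $|\fr|\leqslant Z$. Then $|J_0|_S\asymp B_1/A_1\geqslant Y/Z^2$. Sum \eqref{eq: fixed a} over the multiples of $\fq$ of norm $\ll A_1$, and use Proposition \ref{prop: beta}. This gives
\[
\sum_{J_0}h(J_0)\ll A_1B_1\big(\iota(\fq)|\fq|^{-2}+(Y/Z^2)^{-1/6}\log Y\big)\ll A_1B_1|\fq|^{-1+\varepsilon}.
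\]
By \eqref{eq: cost}, the pattern contributes $\ll AB|\fr|^{-2/3+\varepsilon}$. There are $O(x^{1/2})$ squarefull ideals of norm at most $x$, so these patterns contribute $\ll ABP^{-1/10}$ in all.

Now suppose that $|\fr|>Z$. Fix the part of the pattern that belongs to $\fr'$, and let $\fq$ vary in a dyadic range $|\fq|\asymp Q$. Since $\fq\mid\fa(J_0)$, each $J_0$ arises from $\ll(AB)^\varepsilon$ ideals $\fq$. By Theorem \ref{thm: box} and \eqref{eq: cost}, the contribution is
\[
\ll(AB)^{1+\varepsilon}Q^{-1}|\fr'|^{-2/3}.
\]
The sum over $Q$ and $\fr'$ with $Q^2|\fr'|\gg Z$ is $\ll(AB)^{1+\varepsilon}Z^{-1/10}$. As $AB\leqslant Y^{1+2/\eta}$, this is $o(AB)$ for small $\varepsilon$. The claim \eqref{eq: bad} is proved.

\subsection{Conclusion}
Combine \eqref{eq: good and bad}, \eqref{eq: R asymptotic} and \eqref{eq: bad}. Letting $Y\to\infty$ and then $P\to\infty$, we obtain Proposition \ref{prop: shell}, and with it Theorem \ref{thm: main}. \qed

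\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor: odd}]
If $\sqrt{-3}\in F$, then every $v(3)$ is even, so $r=0$. The Galois action makes $\Cl(L/F)[2]$ a vector space over $\mathbb F_4$. Its order is therefore $1$ or at least $4$, and the density bound follows from the mean value. For $F=\BQ$, a cube-free $m$ is a cube in $\BQ_3$ exactly when $m\equiv\pm1\pmod9$. The mean value $3/2$ forces $h=1$ for at least half of these fields.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: Malle}]
The cubic resolvent of $E$ has discriminant in $-3F^{\times2}$, so it is a pure cubic extension $F(\sqrt[3]J)$. Since $S_4$ is the semidirect product of the Klein four-group and $S_3$, the field $E$ is the $M_J$-torsor attached to a nonzero class in $H^1(F,M_J)$. Conversely, every nonzero class gives such a field, and each field comes from a bounded number of classes.

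Let $\fd$ be the product of the primes outside $S$ at which the class is ramified. It is prime to $\fa(J)\fb(J)$, and the part of $d_{E/F}$ outside $S$ is $(\fa(J)\fb(J)\fd)^2$. At $\fp\mid\fd$, the group $H^1/H^1_\ur$ has at most three nonzero elements. So the number of classes with a given $J$ and $\fd$ is $\ll3^{\omega(\fd)}h(J)$. By \eqref{eq: hyperbola},
\[
N_F(X)\ll\sum_{|\fd|\leqslant X^{1/2}}3^{\omega(\fd)}\frac{X^{1/2}}{|\fd|}\log X\ll X^{1/2}(\log X)^4.
\]
For the lower bound, take only the nonzero classes in $\Sel(J)$, and apply Theorem \ref{thm: main} with $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: tetra}]
A projective Galois representation with image $A_4$ lifts to $\GL_2(\BC)$, uniquely up to twist, and the lift is automorphic by Langlands \cite{Lan}. So the twist classes of tetrahedral $\pi$ correspond bijectively to the $A_4$-quartic extensions $E/F$. The adjoint representation is the three-dimensional constituent of the permutation representation attached to $E$, and its conductor is $d_{E/F}$. The theorem now follows from Corollary \ref{cor: Malle}.
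\end{proof}

\end{document}
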